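\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}

\title{Compact Spin(7) manifolds with isolated conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
This paper constructs compact spaces with holonomy equal to Spin(7) whose singularities are isolated, conical and not of orbifold type. The link is $\SO(5)/\SO(3)$, any number of singular points from 1 to 32 occurs, and every example is a non-collapsed limit of smooth compact manifolds with holonomy Spin(7). The building blocks are nodal Calabi-Yau fourfolds with an antiholomorphic involution. The obstruction to keeping the nodes during the gluing is computed, and then removed, by classifying the closed anti-self-dual forms on the cone. Certain other Calabi-Yau cones carry additional forms of this kind. They give asymptotically conical Calabi-Yau fourfolds which deform to holonomy Spin(7), and this answers a question of Lehmann.
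\end{abstract}
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that a compact space with holonomy Spin(7) can have isolated conical singularities which are not orbifold points. The motivation comes from the moduli space of Spin(7) metrics on a compact 8-manifold. Joyce \cite{JoyceBook} proved that it is a smooth manifold of dimension $1+b^4_-$. Much less is known about its boundary, and a first question is which singularities appear in non-collapsed limits.

In dimension 4, non-collapsed limits of Ricci-flat metrics are orbifolds \cite{Anderson,BKN}. For Calabi-Yau manifolds of higher dimension this is no longer so. Hein and Sun \cite{HeinSun} proved that the Ricci-flat metric on a smoothable nodal Calabi-Yau variety is asymptotic to the Stenzel cone at each node. These were the first compact Ricci-flat spaces with isolated conical singularities other than orbifold points. The result has been extended by Chiu-Sz\'ekelyhidi \cite{ChiuSz} and by Zhang \cite{Zhang}, who removed the smoothability assumption. All of these works depend on the complex Monge-Amp\`ere equation.

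In dimension 7, Karigiannis \cite{Karigiannis} and Karigiannis-Lotay \cite{KL} studied the desingularization and the deformation of compact G$_2$ manifolds with isolated conical singularities, assuming that they exist. The lack of examples is noted in \cite{FHN}. Chen \cite{Chen} proposed to obtain singular spaces with exceptional holonomy by putting the metrics of Hein-Sun into a gluing construction. He carried this out for a doubling construction with holonomy in $\SU(3)$. For the twisted connected sum, where the nodes sweep out circles, he found an obstruction space of infinite dimension.

In dimension 8, the compact manifolds of \cite{JoyceBook,JoyceNew,Clancy,Majewski,Bazaikin} are built close to orbifolds. Conical singularities were studied in M-theory by Gukov-Sparks-Tong \cite{GST}, and Lehmann \cite{Lehmann1} constructed non-compact conically singular spaces with holonomy Spin(7). The compact non-orbifold examples available so far appear to be the Calabi-Yau fourfolds above and their finite quotients, which are locally K\"ahler. The main theorem of this paper gives examples with full holonomy.

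\begin{theorem}\label{Main}
Let $Y$ be a normal projective fourfold with a nowhere vanishing holomorphic 4-form on its smooth part. Let $\sigma$ be an antiholomorphic involution of $Y$. Assume the following.

(1) The singular set of $Y$ consists of a set $N$ of $2k>0$ nodes and a non-empty set $\Sigma$ of points of type $\mathbb{C}^4/\{\pm1,\pm i\}$.

(2) The fixed point set of $\sigma$ is $\Sigma$.

(3) The nodes can be smoothed independently to first order. That is, for the tangent bundle $\mathcal{T}$ of the orbifold $Y\setminus N$ and small balls $U_p$, the restriction map $H^1(Y\setminus N,\mathcal{T})\to\bigoplus_{p\in N}H^1(U_p\setminus\{p\},\mathcal{T})$ is surjective.

Then there are a compact metric space $M_0$ and points $p_1,\dots,p_k\in M_0$ with the following properties.

(a) $M_0\setminus\{p_1,\dots,p_k\}$ is a smooth 8-manifold. Its metric comes from a torsion-free Spin(7) structure and has holonomy equal to $\Spin(7)$.

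(b) Each $p_i$ is a conical singularity as in Definition \ref{Def-conical}, and the tangent cone is the nodal cone of Example \ref{Stenzel}.

(c) $M_0$ is the Gromov-Hausdorff limit of a family of smooth metrics with holonomy $\Spin(7)$ on a compact 8-manifold.
\end{theorem}

The hypotheses can be verified in a family whose general member was used by Joyce \cite{JoyceNew}.

\begin{proposition}\label{Examples}
For every $k$ with $1\le k\le32$, some hypersurface of degree 12 in $\mathbb{P}(1,1,1,1,4,4)$ satisfies the hypotheses of Theorem \ref{Main}.
\end{proposition}

The tangent cone in Theorem \ref{Main} has holonomy $\SU(4)$. Whether a cone with holonomy Spin(7), such as that of Bryant-Salamon \cite{BS}, occurs in a compact space is not decided here.

The space $M_0$ is obtained from $Y/\sigma$ by resolving the orbifold points as in \cite{JoyceNew} and keeping the nodes. The resolution destroys the K\"ahler structure everywhere. The correction which removes the torsion is at first only known to lie in $L^2$, so it may blow up at the nodes. The idea used to control it is that of Sections 5 and 6 of \cite{Chen}. One lists the homogeneous closed and coclosed forms on the cone with rates up to 0. Those which are Lie derivatives along gradients of pluriharmonic functions are exact solutions for the true Calabi-Yau metric as well, and so they can be cut off at no cost. Two things are different in dimension 8. The singular points are isolated, so the obstruction space has finite dimension. On the other hand, the list contains the smoothing of the node, which is not a Lie derivative. It is cancelled by global harmonic forms using hypothesis (3). The same forms are used to prove (c).

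The list depends on an eigenvalue estimate for the quadric threefold, and the estimate fails for some other Fano threefolds. The cause is the harmonic 2-form of borderline rate on the three-dimensional node, which is also the source of the obstruction in Section 7 of \cite{Chen}. This has an application. In the introduction of \cite{Lehmann2}, Lehmann asked whether an asymptotically conical Calabi-Yau fourfold can be deformed to an asymptotically conical metric with holonomy Spin(7). On a compact manifold such a change of holonomy is excluded by topology \cite{JoyceBook}. Nevertheless, the answer is yes.

\begin{theorem}\label{AC}
Let $B$ be a K\"ahler-Einstein Fano threefold with $\mathrm{Ric}=8g$. Suppose that the Hodge Laplacian on 2-forms has an eigenvalue $\mu\in(0,8)$. Then Calabi's Ricci-flat K\"ahler structure on the total space of $K_B$ lies in a family $\Phi_\epsilon$ of complete torsion-free Spin(7) structures, asymptotic to the same cone with rate $\sqrt{1+\mu}-3$, whose holonomy is $\Spin(7)$ for all small $\epsilon\ne0$. There are smooth intersections of two quadrics in $\mathbb{CP}^5$ which have such an eigenvalue.
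\end{theorem}

Several other ideas are borrowed. The $L^2$ estimate and the fixed point argument are those of Joyce \cite{JoyceBook}. The description of obstructions by homogeneous forms on the cone follows \cite{KL}. The use of a global correction term in a desingularization goes back to \cite{Chan,Karigiannis}. The Kaluza-Klein spectrum of $\SO(5)/\SO(3)$ was studied in \cite{CDDF}, and the facts needed here are proved directly.

Section 2 collects background material. Section 3 describes the building blocks and proves Proposition \ref{Examples}. Section 4 contains the analysis on the cone. Parts (a) and (b) of Theorem \ref{Main} are proved in Section 5, and part (c) in Section 6. Section 7 proves Theorem \ref{AC}.

\section{Preliminaries}

\begin{definition}
A 4-form $\Phi$ on an 8-manifold is a Spin(7) structure if at each point it is linearly equivalent to $\Phi_0=\frac12\omega_0^2+\re\Omega_0$, where $\omega_0$ and $\Omega_0$ are the standard forms on $\mathbb{C}^4$. It determines a metric and an orientation. It is torsion-free if $d\Phi=0$.
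\end{definition}

\begin{proposition}
(Chapter 10 of \cite{JoyceBook}) A torsion-free Spin(7) structure is parallel, so its holonomy is contained in $\Spin(7)$. Any Spin(7) structure gives a splitting $\Lambda^4=\Lambda_1\oplus\Lambda_7\oplus\Lambda_{27}\oplus\Lambda_{35}$, with projections $\pi_1,\dots,\pi_{35}$. The summand $\Lambda_{35}$ consists of the anti-self-dual forms. The tangent space at $\Phi$ to the set of Spin(7) structures is the kernel of $\pi_{27}$.
\end{proposition}

In particular $\pi_{27}\Lie_X\Phi=0$ for every vector field $X$. For small $u$, the form $\Phi+u$ is a Spin(7) structure if and only if
\begin{equation}\label{Graph}
\pi_{27}u=Q(u).
\end{equation}
Here $Q$ is a smooth equivariant map into $\Lambda_{27}$ which depends only on $u-\pi_{27}u$ and vanishes to second order at 0. The map $\Pi_\Phi(\Phi+u)=\Phi+u-\pi_{27}u+Q(u)$ retracts a neighborhood of $\Phi$ onto the Spin(7) structures in it.

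Holonomy groups will be identified by two facts. If $g_j\to g$ in $C^2$ on compact sets, then by the Ambrose-Singer theorem the holonomy algebras of $g_j$ contain subspaces which converge to that of $g$. This will be called semicontinuity. Also, a proper subalgebra of $\mathfrak{spin}(7)$ has dimension at most 15, with equality only for the conjugates of $\mathfrak{su}(4)=\mathfrak{so}(6)$.

\begin{example}\label{CY}
A Calabi-Yau structure $(\omega,\Omega)$ in complex dimension 4 gives a torsion-free Spin(7) structure $\Phi=\frac12\omega^2+\re\Omega$. The real anti-self-dual forms are the sums $\re\theta+\omega\wedge\alpha$, where $\theta$ is primitive of type $(3,1)$ and $\alpha$ is real and primitive of type $(1,1)$. The Hodge Laplacian $\Delta$ commutes with the algebraic maps defined by $\omega$ and $\Omega$, and it equals $\nabla^*\nabla$ on 1-forms and on $(0,2)$-forms.

Let $f$ be a real pluriharmonic function. Then $\Lie_{\nabla f}\omega=0$. The form $\Lie_{\nabla f}\Omega$ has type $(3,1)$ because $\Delta f=0$, and it is primitive because $\omega\wedge\Omega=0$. So $\Lie_{\nabla f}\Phi$ is closed and anti-self-dual.
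\end{example}

\begin{lemma}\label{Projection}
On any oriented Riemannian 8-manifold, complete or not, there is a linear map $P$ from $L^2$ 4-forms to $L^2$ anti-self-dual forms such that $dP\psi=d\psi$ and $\|P\psi\|_{L^2}\le2\|\psi\|_{L^2}$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the orthogonal projection of $\psi$ to the closure of $d^*C_c^\infty(\Lambda^5)$. Then $\psi-\gamma$ and $*\gamma$ are closed as distributions. Put $P\psi=\gamma-*\gamma$.
\end{proof}

An anti-self-dual form $\eta$ satisfies $d^*\eta=*d\eta$. So $d\eta$ controls $\eta$ through the interior Schauder estimates for $d+d^*$.

Now consider a Ricci-flat cone $dr^2+r^2g_F$ over a compact 7-manifold $F$, and let $V=r\partial_r$. A $p$-form $\gamma$ is homogeneous of rate $\lambda$ if $\Lie_V\gamma=(\lambda+p)\gamma$.

\begin{proposition}\label{Cone}
(1) A homogeneous harmonic function or 1-form with rate in $(-6,0)$ vanishes.

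(2) If $\gamma$ is harmonic and coclosed, then $V\lrcorner\gamma$ is harmonic.

(3) If $\gamma$ is a harmonic and coclosed $p$-form of rate $\lambda$ and $V\lrcorner\gamma=0$, then $\gamma=r^{\lambda+p}\beta$, where $d_F^*\beta=0$ and $\Delta_F\beta=(\lambda+p)(\lambda+6-p)\beta$.
\end{proposition}
\begin{proof}
In a radially parallel frame, $\nabla^*\nabla=-\partial_r^2-7r^{-1}\partial_r+r^{-2}D$ with $D$ a non-negative operator on $F$. So a rate satisfies $\lambda(\lambda+6)\ge0$, which proves (1). Part (2) follows from $\Delta(V\lrcorner\gamma)=V\lrcorner\Delta\gamma+2d^*\gamma$. Part (3) is the usual formula for $\Delta$ on a cone.
\end{proof}

From now on $\gamma=O(r^a)$ means that $|\nabla^j\gamma|=O(r^{a-j})$ for all $j$. Write $\CC_a$ and $\CC'_a$ for the weighted H\"older spaces $C^{2,1/2}_a$ and $C^{1,1/2}_a$, whose elements have size at most a multiple of $r^a$.

\begin{definition}\label{Def-conical}
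A Spin(7) structure $\Phi$ has a conical singularity at $p$ with tangent cone $(C,\Phi_C)$ if a punctured neighborhood of $p$ can be identified with one of the vertex of $C$ so that $\Phi-\Phi_C=O(r^\delta)$ for some $\delta>0$.
\end{definition}

\begin{theorem}\label{Weights}
(\cite{MP,LM}) For every cone there is a discrete set of critical weights in $\mathbb{R}$ with the following property. Let $a<b$ be non-critical. Suppose that $\gamma\in\CC_a$ and $(d+d^*)\gamma\in\CC'_{b-1}$ near the vertex. Then $\gamma=\gamma_0+\gamma'$ on a smaller neighborhood, where $\gamma'\in\CC_b$ and $\gamma_0$ lies in a finite-dimensional space of solutions of $(d+d^*)\gamma_0=0$. These solutions are sums of powers of $\log r$ times homogeneous forms whose rates have critical real part in $(a,b)$. Both $\gamma_0$ and $\gamma'$ are linear in $\gamma$ and are bounded by a multiple of $\|\gamma\|_{\CC_a}+\|(d+d^*)\gamma\|_{\CC'_{b-1}}$.
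\end{theorem}

\begin{example}\label{Stenzel}
(\cite{Stenzel}) The quadric $C_\epsilon=\{z_1^2+\dots+z_5^2=\epsilon\}$ has the Calabi-Yau structure
\[\Omega_\epsilon=\frac{dz_1\wedge\dots\wedge dz_4}{z_5},\qquad\omega_\epsilon=\frac i2\partial\bar\partial h_\epsilon(|z|^2),\qquad h_\epsilon'(\tau)^4=\frac43\cdot\frac{\tau+2|\epsilon|}{(\tau+|\epsilon|)^2}.\]
Denote its Spin(7) form by $\Phi_{C_\epsilon}$. For $\epsilon=0$ this is the nodal cone $(C,\omega_C,\Omega_C,\Phi_C)$, on which $|z|$ is a multiple of $r^{4/3}$. The link $F=\SO(5)/\SO(3)$ is a simply connected rational homology sphere with $H^4(F,\mathbb{Z})=\mathbb{Z}_2$.

The stabilizer $\SO(3)$ acts on $T^{1,0}C$ as on $\mathbb{C}\oplus\mathbb{C}^3$. So the $\SO(5)$-invariant forms of types $(2,0)$ and $(4,2)$ vanish, and those of types $(4,0)$ and $(3,0)$ are $f(r)\Omega_C$ and $f(r)V\lrcorner\Omega_C$. The cone is not flat, so it is irreducible \cite{Gallot}. Holonomy $\mathrm{Sp}(2)$ would give an invariant $(2,0)$-form. Hence the holonomy of $C$ is $\SU(4)$.

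Let $U$ be $C$ or a ball about the vertex $o$. Since $C$ has depth 4, the group $H^1(U\setminus\{o\},\mathcal{O})$ vanishes. The normal bundle sequence therefore gives
\begin{equation}\label{T1}
H^1(U\setminus\{o\},\mathcal{T})\cong\mathcal{O}(U)/(z_1,\dots,z_5)=\mathbb{C}.
\end{equation}
\end{example}

\begin{theorem}\label{ZhangThm}
(Theorem 1.4 of \cite{Zhang} and the remark after it, extending \cite{HeinSun}) Suppose that the germ of a variety at $p$ is biholomorphic to the germ at the vertex of a Calabi-Yau cone with smooth link. Let $\omega$ be a singular Ricci-flat K\"ahler metric with bounded potential near $p$. Then the biholomorphism can be chosen so that $\omega$ differs from the K\"ahler form of the cone by $O(r^\nu)$ for some $\nu>0$.
\end{theorem}

\section{Nodal Calabi-Yau fourfolds with an involution}

Let $(Y,\sigma)$ be as in Theorem \ref{Main}. For an ample class $H$, the class $H-\sigma^*H$ is ample. By \cite{EGZ} it contains a unique Ricci-flat K\"ahler form $\omega$ with bounded local potentials, and uniqueness gives $\sigma^*\omega=-\omega$. Normalize the holomorphic 4-form so that $(\omega,\Omega)$ is a Calabi-Yau structure and $\sigma^*\Omega=\bar\Omega$. Then $\frac12\omega^2+\re\Omega$ descends to a torsion-free Spin(7) structure $\Phi_Z$ on $Z=Y/\sigma$.

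The space $Z$ has $k$ nodes. By Theorem \ref{ZhangThm}, each has a neighborhood $U_p$ identified holomorphically with $\{r\le r_0\}\subset C$, on which $\omega=\omega_C+O(r^\nu)$. The ratio $\Omega/\Omega_C$ is holomorphic and has modulus 1 at the vertex. After a rotation $z\mapsto e^{i\phi}z$ its value there is 1. So, with $\nu<1$,
\begin{equation}\label{NodeChart}
\Phi_Z=\Phi_C+O(r^\nu)\quad\text{on }U_p.
\end{equation}
By semicontinuity, the holonomy algebra of $Y$ and of $Z$ is $\mathfrak{su}(4)$.

At a point of $\Sigma$, Theorem \ref{ZhangThm} shows that the metric is H\"older continuous on the local cover. Schauder estimates for the Monge-Amp\`ere equation then show that it is a smooth orbifold metric. The local model is given by the following result.

\begin{proposition}\label{ALE}
(Section 4.2 and Proposition 5.3 of \cite{JoyceNew}) There is a group $\Gamma\subset\Spin(7)$ of order 8, acting freely on $\mathbb{R}^8\setminus\{0\}$, such that the tangent space of $Z$ at each point of $\Sigma$, with the forms $\Phi_Z$ and $\pm\omega$, is isomorphic to $(\mathbb{R}^8/\Gamma,\Phi_0,\pm\omega_0)$. There is a smooth complete torsion-free Spin(7) manifold $(W,\Phi_W)$ asymptotic to $\mathbb{R}^8/\Gamma$, with $\Phi_W=\Phi_0+O(r^{-8})$. Its double cover is Calabi's metric on $K_{\mathbb{CP}^3}$, with holonomy $\SU(4)$, and the K\"ahler form is asymptotic to a constant form $\omega_0'\ne\pm\omega_0$.
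\end{proposition}

The stabilizers of $\omega_0$ and $\omega_0'$ in $\mathfrak{spin}(7)$ are distinct. They will be denoted by $\mathfrak{su}(4)$ and $\mathfrak{su}(4)'$.

\begin{proof}[Proof of Proposition \ref{Examples}]
Use coordinates $x_1,\dots,x_4$ of weight 1 and $y_1,y_2$ of weight 4. Put
\[\sigma(x,y)=(\bar x_2,-\bar x_1,\bar x_4,-\bar x_3,\bar y_1,\bar y_2).\]
This is an involution of the weighted projective space. Its fixed points are the real points of the line $x=0$. Call a polynomial $G$ of degree 12 real if $\overline{G\circ\sigma}=G$.

Let $I$ be the span of $y_1$, $y_2$ and $x_j^4-x_1^4$ for $j=2,3,4$. These five polynomials cut out transversally a $\sigma$-invariant set $S$ of 64 points. Let $\mathcal{I}$ be the span of the products $qq'h$, where $q,q'\in I$ and $h$ has degree 4. It is spanned by real polynomials and its base locus is $S$. Its members are singular along $S$, and every Hessian occurs at any given point of $S$. By Bertini's theorem, a general member has nodes at $S$ and no other singular point with $x\ne0$.

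The real members $G$ for which the cubic $G(0,y)$ has three distinct real roots form an open set containing $y_1^3-y_1y_2^2$. This set is Zariski dense in $\mathcal{I}$, so it contains a general member $G$. At each of the three roots, the equation $G=0$ can be solved for a $y$ coordinate. Hence $Y=\{G=0\}$ has a point of type $\mathbb{C}^4/\{\pm1,\pm i\}$ there. The canonical bundle is trivial by adjunction. So (1) and (2) hold with $k=32$.

For $p=[1:a_2:a_3:a_4:0:0]\in S$, the polynomial
\[G_p=x_1^3\prod_{j=2}^4\frac{x_j^4-x_1^4}{x_j-a_jx_1}\]
has degree 12 and vanishes at every point of $S$ except $p$. So polynomials of degree 12 take arbitrary values at the nodes. The normal bundle sequence of $Y\setminus N$ maps such a polynomial to $H^1(Y\setminus N,\mathcal{T})$. Under (\ref{T1}), the restriction of this class to $U_p$ is the value at $p$. This proves (3).

A real polynomial close to $G$ has one critical point near each $p\in S$ in the chart $x_1=1$, and it is nondegenerate. Choose one $p$ from each $\sigma$-orbit. The critical values define a map from real polynomials near $G$ to $\mathbb{C}^{32}$. Its derivative is evaluation at the chosen points, so it is a submersion. Hence there are real polynomials arbitrarily close to $G$ for which exactly $k$ of these values vanish. Their zero sets have exactly $2k$ nodes. The conditions on the cubic and on the values at the nodes are open, so (1), (2) and (3) hold.
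\end{proof}

\section{Anti-self-dual forms on the nodal cone}

This section finds all homogeneous closed anti-self-dual forms on $C$ with rates in $[-4,0]$. The first one comes from the smoothing. As in \cite{ConlonHein}, the map
\[\Psi_\epsilon(z)=z+\frac{\epsilon\bar z}{2|z|^2}\]
identifies $\{|z|^2>|\epsilon|\}\subset C$ with the complement of a compact set in $C_\epsilon$. The form $\Psi_\epsilon^*\Omega_\epsilon$ is holomorphic in $\epsilon$. Let $\zeta$ be its derivative at $\epsilon=0$. Write $m_w(z)=wz$. Let $A$ be the projection, given by averaging over $\SO(5)\times\mathrm{U}(1)$, onto the $\SO(5)$-invariant forms $\gamma$ with $m_w^*\gamma=w\gamma$ for $|w|=1$.

\begin{lemma}\label{Zeta}
(1) $\zeta$ is a non-zero closed primitive $(3,1)$-form of rate $-\frac83$.

(2) $A\zeta=\zeta$, and $A\bar\partial u=0$ for every $(3,0)$-form $u$.

(3) On $U\setminus\{o\}$, every $\bar\partial$-closed $(3,1)$-form is $c\zeta+\bar\partial u$ for some $c\in\mathbb{C}$.

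(4) $\Psi_\epsilon^*\Phi_{C_\epsilon}=\Phi_C+\re(\epsilon\zeta)+O(|\epsilon|^2r^{-16/3})$.
\end{lemma}
\begin{proof}
The form $\zeta$ is closed and $\SO(5)$-invariant. Since $m_w\circ\Psi_\epsilon=\Psi_{w^2\epsilon}\circ m_w$ and $m_w^*\Omega_{w^2\epsilon}=w^3\Omega_\epsilon$, it satisfies $m_w^*\zeta=w\zeta$ for all $w\in\mathbb{C}^*$. So $A\zeta=\zeta$ and the rate is $\frac43-4$. On invariant forms of types $(4,0)$ and $(3,0)$, the group $\mathrm{U}(1)$ acts by $w^3$. Hence $A$ kills all forms of these types, and (2) follows.

As a derivative of decomposable forms, $\zeta$ has only components of types $(4,0)$ and $(3,1)$. The first vanishes because $A\zeta=\zeta$. The second is not zero because $\bar z_1/|z|^2$ is not holomorphic. The form $\omega_C\wedge\zeta$ is invariant of type $(4,2)$, so it vanishes. This proves (1). By (2), $\zeta$ is not $\bar\partial$-exact. So (3) follows from (\ref{T1}) and the isomorphism $\mathcal{T}\cong\Lambda^{3,0}$.

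By scaling, it is enough to check (4) on a fixed annulus. There $h_\epsilon'-h_0'$, $|\Psi_\epsilon|^2-|z|^2$ and $\bar\Psi_\epsilon\cdot d\Psi_\epsilon-\bar z\cdot dz$ are all $O(|\epsilon|^2)$, because $z\cdot z=0$. Since $\omega_\epsilon=\frac12d(h_\epsilon'(|z|^2)\operatorname{Im}(\bar z\cdot dz))$, it follows that $\Psi_\epsilon^*\omega_\epsilon=\omega_C+O(|\epsilon|^2)$.
\end{proof}

The next step is an eigenvalue estimate. The link $F$ is a circle bundle over the quadric $B=\SO(5)/(\SO(3)\times\SO(2))$, which is a Hermitian symmetric space with $\mathrm{Ric}=8g$. The fibers are the orbits of the unit Reeb field $\xi=JV$. Its dual 1-form $\vartheta$ satisfies $d\vartheta=2\omega_B$.

\begin{lemma}\label{Casimir}
Let $\beta\ne0$ be a function or a horizontal $(1,1)$-form on $F$. Suppose that $\beta$ lies in the $\SO(5)$-isotypic component of highest weight $(a,b)$, where $a\ge b\ge0$ are integers, and that $m_w^*\beta=w^l\beta$ for $|w|=1$. Then $|l|\le a$ and
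\[\frac{(\Delta_F\beta,\beta)}{\|\beta\|^2}\ge\frac83(a^2+3a+b^2+b)-\frac89l^2\ge\frac{16}9a^2+8a.\]
\end{lemma}
\begin{proof}
View $\beta$ as a form on $B$ with values in $\mathcal{O}(l)$. It is a section of the homogeneous bundle with fiber $E\otimes\mathbb{C}_l$, where $E=\mathbb{C}$ or $\Lambda^{1,1}$. The factor $\SO(2)$ acts trivially on $E$. By Frobenius reciprocity, $l$ is a weight of $\SO(2)$ in the representation $(a,b)$, so $|l|\le a$.

Use the invariant inner product on $\mathfrak{so}(5)$ which induces $g_B$. The Casimir eigenvalue of the adjoint representation $(1,1)$ is twice the Einstein constant. So that of $(a,b)$ is $\frac83(a^2+3a+b^2+b)$, and that of $\mathbb{C}_l$ is $\frac83l^2$. On a symmetric space, $\nabla^*\nabla$ is the Casimir operator of the group minus that of the isotropy group on the fiber. The Riemannian curvature term in the Weitzenb\"ock formula is the Casimir operator of the isotropy group on $E$ (see Section 5 of \cite{MS}). The curvature of $\mathcal{O}(l)$ is a multiple of $\omega_B$. On $(p,q)$-forms it contributes a multiple of $p-q$, which is zero here. Therefore
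\[\|d_B\beta\|^2+\|d_B^*\beta\|^2=\frac83(a^2+3a+b^2+b-l^2)\|\beta\|^2.\]
The forms $d_B\beta$ and $d_B^*\beta$ are the horizontal parts of $d_F\beta$ and $d_F^*\beta$. In addition $\xi\lrcorner d_F\beta=\frac43il\beta$, which contributes $\frac{16}9l^2\|\beta\|^2$.
\end{proof}

A homogeneous harmonic function with rate in $(0,2]$ restricts to an eigenfunction on $F$ with eigenvalue in $(0,16]$, so it has $a=1$. The $\SO(3)$-fixed subspaces of $\mathbb{C}^5$ and $\Lambda^2\mathbb{C}^5$ have dimensions 2 and 1. So the real functions with $a=1$ form a space of dimension 20. This space is accounted for by the real parts of linear functions of $z$, with rate $\frac43$, and the Hamiltonians of the fields $K\in\mathfrak{so}(5)$, with rate 2. The latter have gradients $JK$, and they are harmonic because $\Lie_{JK}\Omega_C=i\Lie_K\Omega_C=0$.

The following lemma is a case of a result of Cheeger-Tian \cite{CheegerTian}.

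\begin{lemma}\label{OneForms}
A real homogeneous harmonic 1-form $\gamma$ with rate $\lambda\in(-6,1]$ equals $df+c\,r\,dr+K^\flat$. Here $f$ is a harmonic function of rate $\lambda+1\in\{\frac43,2\}$ or zero, $K$ is a Killing field of $F$, and $c$ and $K$ vanish unless $\lambda=1$.
\end{lemma}
\begin{proof}
By Proposition \ref{Cone}(1), it can be assumed that $\lambda\ge0$. For the same reason $d^*\gamma$ is a constant, which is zero unless $\lambda=1$. Subtract a multiple of $r\,dr$ to make it zero. Then $V\lrcorner\gamma$ is harmonic. Subtract $d(V\lrcorner\gamma)/(\lambda+1)$. The rest comes from a coclosed 1-form $\beta$ on $F$ with eigenvalue $(\lambda+1)(\lambda+5)\le12$. Since $\mathrm{Ric}_F=6g_F$, the Bochner formula gives $(\Delta_F\beta,\beta)=12\|\beta\|^2+\frac12\|\Lie_{\beta^\sharp}g_F\|^2$. So $\beta$ is dual to a Killing field, and it vanishes unless $\lambda=1$.
\end{proof}

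Killing fields preserve $\omega_C$ because the holonomy is $\SU(4)$. So every harmonic vector field of rate 1 is holomorphic.

\begin{proposition}\label{Classification}
Let $\eta\ne0$ be a real closed anti-self-dual form on $C$ which is homogeneous with rate $\lambda\in[-4,0]$. Then one of the following holds.

(1) $\lambda=-\frac83$ and $\eta=\re(c\zeta)$ with $c\in\mathbb{C}$.

(2) $\lambda=-\frac23$ and $\eta=\Lie_{\nabla f}\Phi_C$, where $f$ is the real part of a linear function.

(3) $\lambda=0$ and $\eta=\Lie_{JK}\Phi_C$ with $K\in\mathfrak{so}(5)$.
\end{proposition}
\begin{proof}
Write $\eta=\re\theta+\omega_C\wedge\alpha$ as in Example \ref{CY}. Since $\eta$ is harmonic, so is $\alpha$. The harmonic 1-form $d^*\alpha$ has rate in $[-5,-1]$, so it vanishes. Hence $V\lrcorner\alpha$ is harmonic. It is also annihilated by $V$. By Lemma \ref{OneForms}, it equals $K^\flat$ for a Killing field $K$, which is zero unless $\lambda=0$.

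The form $dK^\flat$ is harmonic, coclosed and of type $(1,1)$, and $V\lrcorner dK^\flat=2K^\flat$. So $\alpha-\frac12dK^\flat$ is annihilated by $V$, and then by $\xi$ because of its type. By Proposition \ref{Cone}(3), it equals $r^{\lambda+2}\beta$, where $\beta$ is a coclosed horizontal $(1,1)$-form with eigenvalue
\[(\lambda+2)(\lambda+4)\le8.\]
By Lemma \ref{Casimir}, $\beta$ is $\SO(5)$-invariant. So it is a multiple of $\omega_B=\frac12d\vartheta$. Being both exact and coclosed, it vanishes.

Thus $2\alpha=dK^\flat=-\Lie_{JK}\omega_C$. Since $\alpha$ is primitive, $JK$ is divergence-free. So the Hamiltonian of $K$ is harmonic of rate 2, and $K\in\mathfrak{so}(5)$. It follows that $\Lie_{JK}\Phi_C=-2\omega_C\wedge\alpha$. After subtracting a form of type (3), it can be assumed that $\alpha=0$.

Comparison of types now gives $d\theta=0$, and $\theta$ is coclosed because it is anti-self-dual. It is enough to treat each $\SO(5)$-isotypic component of $\theta$. By Lemma \ref{Zeta}, $\theta=c\zeta+\bar\partial u$, with $u$ in the same isotypic component. The form $c\zeta=A\theta$ has rate $\lambda$, so it can be subtracted. Then $\Delta u=2\bar\partial^*\theta=0$. Hence $u=X\lrcorner\Omega_C$ for a real harmonic vector field $X$.

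Since $F$ is homogeneous, an isotypic space of sections over $F$ has finite dimension. For every eigenvalue of the operator $D$ in the proof of Proposition \ref{Cone}, the two corresponding rates are real and distinct. So $X$ is a finite sum of homogeneous harmonic fields. Only the term of rate $\lambda+1$ contributes to $\theta$. By Lemma \ref{OneForms}, this term is either holomorphic, in which case $\theta=0$, or it is $\nabla f$ with $f$ as in (2). In the second case $\re\theta=\Lie_{\nabla f}\Phi_C$ by Example \ref{CY}.
\end{proof}

This gives the counterpart of the local expansion in Section 6 of \cite{Chen}. Call $\delta>0$ small if $\delta<\frac12$ and no critical weight has distance in $(0,\delta]$ from $-4$, $-\frac83$, $-\frac23$ or $0$.

\begin{proposition}\label{Expansion}
Let $g$ be a metric on $\{0<r\le r_0\}\subset C$ with $g-g_C\in\CC_\nu$. Let $\delta<\nu$ be small. Let $\eta\in L^2$ be anti-self-dual for $g$. Then the following statements hold on $\{r\le r_0/2\}$.

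(1) If $d\eta\in\CC'_{-11/3+\delta}$, there is a unique $c(\eta)\in\mathbb{C}$ with $\eta-\re(c(\eta)\zeta)\in\CC_{-8/3+\delta}$. It satisfies
\[|c(\eta)|\lesssim\|\eta\|_{L^2}+\|d\eta\|_{\CC'_{-11/3+\delta}},\]
with a constant which is uniform under small perturbations of $g$ in $\CC_\nu$.

(2) Let $g$ be the metric of $\Phi_Z$ in (\ref{NodeChart}). Let $\mathcal{V}$ be the space of vector fields $\nabla^gf+JK$, with $f$ and $K$ as in Proposition \ref{Classification}. If $d\eta\in\CC'_{\delta-1}$ and $c(\eta)=0$, then there is $X\in\mathcal{V}$, depending linearly on $\eta$, such that
\[\|X\|_{\mathcal{V}}+\|\eta-\Lie_X\Phi_Z\|_{\CC_\delta}\lesssim\|\eta\|_{L^2}+\|d\eta\|_{\CC'_{\delta-1}}.\]
\end{proposition}
\begin{proof}
Rescaled Schauder estimates give $\eta\in\CC_{-4}$. The weight is then raised in finitely many steps. Each step shrinks the neighborhood, and the part which is lost is covered by interior estimates.

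Suppose that $\eta\in\CC_a$ and $d\eta\in\CC'_{b-1}$, where $a,b$ are non-critical, $-4-\delta\le a<b\le\delta$ and $b\le a+\nu$. Then $(d+d^*_{g_C})\eta\in\CC'_{b-1}$. So Theorem \ref{Weights} gives $\eta=\eta_0+\eta'$ with $\eta'\in\CC_b$. The $g_C$-self-dual part of $\eta$ lies in $\CC_b$. Hence $\eta_0$ is a $g_C$-anti-self-dual 4-form, and so it is closed. The restrictions $\beta(r)$ of such a form to the level sets of $r$ determine it, and they satisfy $r\partial_r\beta=\pm d_F{*_F}\beta$. The operator $d_F*_F$ is symmetric on 4-forms. So $\eta_0$ has no logarithms and no non-real rates. It is therefore a sum of forms from Proposition \ref{Classification} with rates in $(a,b)$.

Repeating this step up to $b=-\frac83+\delta$ proves (1). In case (2), continue up to $b=-\frac23+\delta$. The only term which appears is $\Lie_{\nabla f}\Phi_C$. It differs from $\Lie_{\nabla^gf}\Phi_Z$ by $O(r^{-2/3+\nu})$. Since $f$ is pluriharmonic, the latter form is exactly closed and $g$-anti-self-dual by Example \ref{CY}. Subtract it and continue up to $b=\delta$. The last term is $\Lie_{JK}\Phi_C$, which differs from $\Lie_{JK}\Phi_Z$ by $O(r^\nu)$. The estimates follow from those in Theorem \ref{Weights}.
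\end{proof}

\section{Gluing construction of singular Spin(7) manifolds}

This section proves parts (a) and (b) of Theorem \ref{Main}. Fix a small $\delta<\nu$. The numbers $c(\eta)$ at the $k$ nodes are the obstruction to keeping the singularities, and the first task is to realize them by global forms.

\begin{proposition}\label{Global}
There is a real linear map $c\mapsto\eta_c$ from $\mathbb{C}^k$ to the closed anti-self-dual $L^2$ forms on $Z$ such that $\eta_c$ has coefficient $c_p$ at each node $p$. These forms are smooth in the orbifold sense at $\Sigma$.
\end{proposition}
\begin{proof}
Work on the orbifold $Y\setminus N$, and prescribe $c_p$ for all $p\in N$. By hypothesis (3), there is a $\bar\partial$-closed $(3,1)$-form $\theta$ which equals $c_p\zeta+\bar\partial u_p$ near each $p$. After cutting off $u_p$, it equals $c_p\zeta$ near $p$. So $\theta\in L^2$. Let $\theta'$ be its projection to the orthogonal complement of $\bar\partial C_c^\infty(\Lambda^{3,0})$. Then $\bar\partial\theta'=0$ and $\bar\partial^*\theta'=0$.

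Write $\omega\wedge\theta'=\Omega\wedge\beta$, where $\beta$ is a harmonic $(0,2)$-form in $L^2$. Then $\nabla^*\nabla\beta=0$. So $|\beta|$ is subharmonic, and $\beta=O(r^{-4})$ at the nodes. The function $r^{-5}$ is superharmonic near a node. The maximum principle for $|\beta|-\varepsilon r^{-5}$, with $\varepsilon\to0$, shows that $\beta$ is bounded. Hence $\nabla\beta=O(r^{-1})$, and integration by parts gives $\nabla\beta=0$. Since the holonomy algebra is $\mathfrak{su}(4)$, $\beta=0$.

Thus $\theta'$ is primitive and therefore anti-self-dual. The equation $\bar\partial^*\theta'=0$ becomes $\partial\theta'=0$, so $\theta'$ is closed. Apply Proposition \ref{Expansion}(1) to $\re\theta'$ and take the $(3,1)$ part. This gives $\theta'-c_p'\zeta\in\CC_{-8/3+\delta}$ for some $c'_p$. On the other hand, $\theta-\theta'$ is an $L^2$ limit of $\bar\partial$-exact forms. So $A\theta'=c_p\zeta$ near $p$ by Lemma \ref{Zeta}(2). Hence $c'_p=c_p$.

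Finally, prescribe the given coefficient at one node of each $\sigma$-orbit and zero at the other. Then $\re\theta'+\sigma^*\re\theta'$ descends to the required form. Do this for a real basis of $\mathbb{C}^k$ and extend linearly.
\end{proof}

Next comes the approximate solution. Let $t>0$ be small and put $\rho=t^{4/5}$. In normal coordinates at a point of $\Sigma$, $\Phi_Z=\Phi_0+O(r^2)$. Rescale $W$ so that its form is $\Phi_{W,t}=\Phi_0+O(t^8r^{-8})$. On the annulus $\rho\le r\le2\rho$, the difference $\Phi_Z-\Phi_{W,t}$ is closed and is $O(t^{8/5})$. The annulus has no real cohomology in degree 4, so the difference is $d\tau$ with $\tau=O(\rho t^{8/5})$.

Fix a cut-off function $\chi$ which is 0 near $(-\infty,1]$ and 1 near $[2,\infty)$. Replace $\{r\le\rho\}$ by the corresponding part of $W$ at each point of $\Sigma$, and call the result $M_0$. Let $\Xi_t$ be the closed form which equals $\Phi_{W,t}$ inside, $\Phi_{W,t}+d(\chi(r/\rho)\tau)$ on the annuli, and $\Phi_Z$ outside. Put $\Phi_t=\Pi_{\Phi_0}(\Xi_t)$ on the annuli and $\Phi_t=\Xi_t$ elsewhere. This is a smooth Spin(7) structure away from the nodes.

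Let $\varrho$ be a function comparable to $\max(r,t)$ near the glued pieces, to $r$ near the nodes, and to 1 elsewhere. Around each point $x$, take the ball whose radius is a small fixed multiple of $\varrho(x)$. After rescaling to unit size, these balls have uniformly bounded geometry. Let $|\gamma|_x$ be the $C^{2,1/2}$ norm of $\gamma$ on this ball, with derivatives of order $j$ weighted by $\varrho(x)^j$. Define
\[\|\gamma\|_t=\|\gamma\|_{L^2}+\sup_xw(x)|\gamma|_x,\]
where $w=r^{-\delta}$ on the sets $\{r\le r_0/4\}\subset U_p$ and $w=\varrho^4$ elsewhere. From now on the constants in $\lesssim$ do not depend on $t$. Then
\begin{equation}\label{Norms}
|\gamma|_x\lesssim t^{-4}\|\gamma\|_t,\qquad\|\Xi_t-\Phi_t\|_t\lesssim\rho^4t^{8/5}=t^{24/5}.
\end{equation}
Lemma \ref{Projection} and the rescaled Schauder estimates give
\begin{equation}\label{Schauder}
\|P\psi\|_{L^2}+\sup_x\varrho(x)^4|P\psi|_x\lesssim\|\psi\|_t.
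\end{equation}

\begin{proposition}\label{Inverse}
For small $t$, there is a linear map $R$ from sections of $\Lambda_{27}$ to closed 4-forms such that $\pi_{27}R\psi=\psi$ and $\|R\psi\|_t\lesssim\|\psi\|_t$. Moreover, $(\pi_1+\pi_7)R\psi$ is smooth and is $O(r^\delta)$ at the nodes.
\end{proposition}
\begin{proof}
Near a point of $\Sigma$, the Poincar\'e lemma gives $\eta_c=d\tau_c$ with $\tau_c=O(|c|r)$. Replace $\eta_c$ there by $d(\chi(r/2\rho)\tau_c)$. The result is a closed form $\hat\eta_c$ on $M_0$. It is anti-self-dual for $\Phi_t$ except on the annuli $2\rho\le r\le4\rho$, where it is $O(|c|)$.

Given $\psi$, let $c\in\mathbb{C}^k$ consist of the coefficients of $P\psi$ at the nodes. Since $dP\psi=d\psi$, Proposition \ref{Expansion}(1) gives $|c|\lesssim\|\psi\|_t$. At each node $p$, Proposition \ref{Expansion}(2) applies to $P\psi-\eta_c$ and gives $X_p\in\mathcal{V}$. Let $\chi_p$ be a fixed function which is supported in $U_p$ and equals 1 on $\{r\le r_0/2\}$. Define
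\[R_0\psi=\psi-P\psi+\hat\eta_c+\sum_p\Lie_{\chi_pX_p}\Phi_t.\]
This form is closed, because $\Phi_t=\Phi_Z$ on $U_p$. It satisfies $\|R_0\psi\|_t\lesssim\|\psi\|_t$, by Proposition \ref{Expansion}(2) near the nodes and by (\ref{Schauder}) elsewhere.

The projection $\pi_{27}$ kills $P\psi$. It also kills the Lie derivatives, including the terms which contain $d\chi_p$. So
\[\|\pi_{27}R_0\psi-\psi\|_t=\|\pi_{27}\hat\eta_c\|_t\lesssim\rho^4\|\psi\|_t.\]
For small $t$, put $R=R_0(\pi_{27}R_0)^{-1}$.

Only the smooth forms $\hat\eta_c$ and $\Lie_{\chi_pX_p}\Phi_t$ have components in $\Lambda_1\oplus\Lambda_7$. Near a node, these components come from $\Lie_{JK}\Phi_Z$ alone. They are $O(r^\nu)$ because $\Lie_{JK}\Phi_C$ is anti-self-dual on $C$.
\end{proof}

The next lemma uses only the first inequality in (\ref{Norms}) and the conclusion of Proposition \ref{Inverse}. It will be applied again in Section 6.

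\begin{lemma}\label{Perturb}
Suppose that $\Xi_t$ is smooth and closed, that it equals $\Phi_t$ near the nodes, and that $\|\Xi_t-\Phi_t\|_t=o(t^4)$. Then for small $t$ there is a smooth torsion-free Spin(7) structure $\tilde\Phi_t$ with $\|\tilde\Phi_t-\Phi_t\|_t\lesssim\|\Xi_t-\Phi_t\|_t$, and $\tilde\Phi_t-\Phi_t=O(r^\delta)$ at the nodes.
\end{lemma}
\begin{proof}
Put $\phi=\Xi_t-\Phi_t$ and consider the equation
\begin{equation}\label{Fixed}
u=\phi+R(Q(u)-\pi_{27}\phi).
\end{equation}
If $u$ and $u'$ have norm $o(t^4)$, then
\[\|Q(u)-Q(u')\|_t\lesssim t^{-4}(\|u\|_t+\|u'\|_t)\|u-u'\|_t.\]
So the right side of (\ref{Fixed}) is a contraction of a ball whose radius is a fixed multiple of $\|\phi\|_t$. Let $u$ be the fixed point. Then $\tilde\Phi_t=\Phi_t+u$ is closed, and it is a Spin(7) structure by (\ref{Graph}).

The form $v=(\pi_1+\pi_7)u$ is smooth and is $O(r^\delta)$ at the nodes. The component $\eta=\pi_{35}u$ solves $d(\eta+Q(v+\eta))=-d(\Phi_t+v)$. The symbol of $d$ on $\Lambda_{35}$ is injective and $u$ is pointwise small. So this system is overdetermined elliptic. Interior regularity on the rescaled balls gives smoothness and the bounds on all derivatives.
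\end{proof}

By (\ref{Norms}), the lemma applies. Together with (\ref{NodeChart}), it gives $\tilde\Phi_t=\Phi_C+O(r^\delta)$ at each node. This proves (b). Part (a) is completed by the following proposition.

\begin{proposition}
For small $t$, the holonomy of $\tilde\Phi_t$ is $\Spin(7)$.
\end{proposition}
\begin{proof}
Away from the nodes, $|\tilde\Phi_t-\Phi_t|_x\lesssim t^{24/5}\varrho^{-4}$. So $\tilde\Phi_t\to\Phi_Z$ in $C^2$ on compact subsets of the smooth part of $Z$. After rescaling by $t^{-1}$, also $\tilde\Phi_t\to\Phi_W$ in $C^2$ on compact subsets of $W$.

Fix a point of $\Sigma$, a ray in $\mathbb{R}^8/\Gamma$ and a large number $T$. On the segment $Tt\le r\le T^{-1}$ of the ray, the Christoffel symbols of $\tilde\Phi_t$ in Euclidean coordinates are bounded by a multiple of $r+t^8r^{-9}+t^{24/5}r^{-5}$. So parallel transport along the segment differs from the identity by $O(T^{-2})$.

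As $T\to\infty$, the holonomy algebra of $Z$ at $r=T^{-1}$ tends to $\mathfrak{su}(4)$, and that of $W$ at $r=T$ tends to $\mathfrak{su}(4)'$. Choose $T$ large and then $t$ small. By semicontinuity at the two ends of the segment, the holonomy algebra of $\tilde\Phi_t$ contains one 15-dimensional subspace close to $\mathfrak{su}(4)$ and another close to $\mathfrak{su}(4)'$. These subspaces are distinct. So the algebra has dimension greater than 15 and equals $\mathfrak{spin}(7)$.
\end{proof}

\section{Smoothing of the nodes}

This section proves part (c) of Theorem \ref{Main}. The Stenzel metric approaches its cone with rate $-\frac83$, which is too slow for a direct use of Lemma \ref{Perturb}. Its leading term has to be extended over $M_0$ first.

\begin{lemma}
For small $t$, there is a closed form $\tilde\eta$ on $M_0$, anti-self-dual for $\tilde\Phi_t$, such that $\tilde\eta=\re(c_p\zeta)+O(r^{-8/3+\delta/2})$ with $c_p\ne0$ at every node $p$.
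\end{lemma}
\begin{proof}
Take $\hat\eta_c$ with $c=(1,\dots,1)$, and let $\psi$ be its self-dual part for $\tilde\Phi_t$. The estimates of Section 5 give $\|\psi\|_{L^2}\lesssim\rho^4+t^{4/5}$, and $\|\psi\|_{\CC_{-8/3+\delta}}\lesssim t^{24/5}$ near the nodes. With $P$ defined by $\tilde\Phi_t$, the form $\tilde\eta=\hat\eta_c-\psi+P\psi$ is closed and anti-self-dual.

Apply Proposition \ref{Expansion}(1) with $(\delta,\delta/2)$ in place of $(\nu,\delta)$. The constant is uniform in $t$, because $\tilde\Phi_t-\Phi_Z\to0$ in $\CC_\delta$ near the nodes. So the coefficients of $P\psi$ tend to 0, and those of $\tilde\eta$ tend to 1. Elliptic regularity gives the higher derivatives of the remainder.
\end{proof}

Fix such a $t$ and write $\tilde\Phi=\tilde\Phi_t$. Choose $\kappa>0$ with $(1-\kappa)(4+\delta/2)>4$. For small $s>0$, put $\epsilon_p=c_ps^{8/3}$, and now let $\rho=s^{1-\kappa}$. On the annulus $\rho\le r\le2\rho$ about $p$, Lemma \ref{Zeta}(4) gives
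\[\tilde\Phi+s^{8/3}\tilde\eta-\Psi_{\epsilon_p}^*\Phi_{C_{\epsilon_p}}=O(E),\qquad E=\rho^{\delta/2}+(s/\rho)^{16/3}.\]
Since $H^4(F,\mathbb{R})=0$, this closed form has a primitive which is $O(\rho E)$. Cut off the primitive as in Section 5. The result is a closed form $\Xi_s$ on a smooth compact manifold $M$, equal to $\Phi_{C_{\epsilon_p}}$ inside the annuli and to $\tilde\Phi+s^{8/3}\tilde\eta$ outside. Put $\Phi_s=\Pi_{\tilde\Phi}(\Xi_s)$ on and outside the annuli, and $\Phi_s=\Xi_s$ inside.

Define $\|\cdot\|_s$ as before, with $\varrho$ comparable to $\max(r,s)$ near the former nodes and to 1 elsewhere, and with $w=\varrho^4$ everywhere. The difference $\Xi_s-\Phi_s$ is $O(E)$ on the annuli. Outside them it equals $-Q(s^{8/3}\tilde\eta)=O((s/\varrho)^{16/3})$. Hence
\[\|\Xi_s-\Phi_s\|_s\lesssim\rho^{4+\delta/2}+s^4(s/\rho)^{4/3}=o(s^4).\]
There are no nodes left. So by (\ref{Schauder}), the map $R\psi=\psi-P\psi$ has the properties in Proposition \ref{Inverse}. Lemma \ref{Perturb} gives torsion-free Spin(7) structures $\tilde\Phi_s$ on $M$ with $\sup_x|\tilde\Phi_s-\Phi_s|_x\to0$.

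These structures converge to $\tilde\Phi$ in $C^2$ on compact sets away from the nodes. By semicontinuity, their holonomy is $\Spin(7)$ for small $s$. Outside the annuli the bi-Lipschitz constant between the two metrics tends to 1, and each remaining piece has diameter $O(\rho)$. So $(M,\tilde\Phi_s)$ converges to $M_0$ in the Gromov-Hausdorff sense. This completes the proof of Theorem \ref{Main}.

\section{Other cones and asymptotically conical deformations}

This section proves Theorem \ref{AC}. It shows what happens when the eigenvalue bound in the proof of Proposition \ref{Classification} fails.

Let $B$ be a K\"ahler-Einstein Fano threefold with $\mathrm{Ric}=8g$. In this section $C$ denotes the complement of the zero section in $K_B$, with its Calabi-Yau cone structure. Put $e=2\partial\log r$. Then
\[de=2i\omega_B,\qquad\omega_C=r^2\Big(\frac i2e\wedge\bar e+\omega_B\Big).\]
The manifold $K_B$ is simply connected. Calabi's metric \cite{Calabi} on it has holonomy $\SU(4)$, and its Spin(7) form is $\Phi=\Phi_C+O(r^{-8})$ as $r\to\infty$.

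\begin{lemma}\label{Extra}
Let $\beta\ne0$ be a real 2-form on $B$ with $\Delta\beta=\mu\beta$ and $0<\mu<8$. Put $m=1+\sqrt{1+\mu}$. Then $\beta$ is primitive of type $(1,1)$, and
\[\eta=\omega_C\wedge r^{m-2}\beta+\frac{r^m}m\big(ie\wedge\partial\beta-i\bar e\wedge\bar\partial\beta\big)\]
is a closed anti-self-dual form on $C$ with rate $\lambda=m-4\in(-2,0)$.
\end{lemma}
\begin{proof}
By the Bochner formula, $\Delta\ge8$ on 1-forms and on $(2,0)$-forms of $B$. The non-zero eigenvalues on functions are then at least 8 as well. So $\beta$ is coclosed, primitive and of type $(1,1)$. The K\"ahler identities show that $\partial\beta$ is primitive and that $\Lambda(i\partial\bar\partial\beta)=-\frac\mu2\beta$. On a threefold this means
\[\omega_B\wedge\partial\beta=0,\qquad i\partial\bar\partial\beta=-\frac\mu2\,\omega_B\wedge\beta.\]
It follows that $r^{m-2}\beta$ and $e\wedge\partial\beta$ are primitive on $C$, so $\eta$ is anti-self-dual. The $(4,1)$ part of $d\eta$ vanishes. The $(3,2)$ part is $r^m$ times
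\[\frac{m-2}2e\wedge\omega_B\wedge\beta+\frac i2e\wedge\bar e\wedge\partial\beta-\frac i2e\wedge\bar e\wedge\partial\beta+\frac ime\wedge\partial\bar\partial\beta.\]
This equals $\frac1{2m}(m(m-2)-\mu)\,e\wedge\omega_B\wedge\beta$, which is zero. Since $\eta$ is real, $d\eta=0$.
\end{proof}

\begin{proposition}
Let $\eta$ be as in Lemma \ref{Extra}. For some $a\in(2\lambda,\lambda)$, there is a family of torsion-free Spin(7) structures $\Phi_\epsilon=\Phi_C+\epsilon\eta+O(r^a)$ on $K_B$ which equals $\Phi$ at $\epsilon=0$. For small $\epsilon\ne0$, the holonomy is $\Spin(7)$.
\end{proposition}
\begin{proof}
The existence is an instance of the unobstructedness proved in \cite{Lehmann2}. Here is a direct argument, in which the weighted spaces refer to the end of $K_B$. For generic $a\in(2\lambda,\lambda)$, the operator $\Delta:C^{4,1/2}_{a+2}\to\CC_a$ on self-dual forms is Fredholm. Its image is the annihilator of the space $\mathcal{H}$ of harmonic self-dual forms which are $O(r^{-8-a})$ \cite{LM,MP}. Since $a>-4$, these forms lie in $L^2\cap\CC_a$. So they are closed, and they form a complement to the image. Write $\psi=\Delta\gamma+h$ with $h\in\mathcal{H}$, where $\gamma$ and $h$ are bounded linear functions of $\psi$. Then $R\psi=2dd^*\gamma+h\in\CC_a$ is closed and has self-dual part $\psi$.

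Since $\eta=d(V\lrcorner\eta)/m$, there is a closed form $\hat\eta$ on $K_B$ which equals $\eta$ near infinity. Its self-dual part is $O(r^{\lambda-8})$. Put $\phi=\epsilon\hat\eta$. Since $2\lambda<a$, the implicit function theorem solves (\ref{Fixed}) with $u-\phi\in\CC_a$ for small $\epsilon$. As in Lemma \ref{Perturb}, $\Phi_\epsilon=\Phi+u$ is smooth and torsion-free, and the bounds hold for all derivatives.

Suppose that $\epsilon\ne0$ is small and that the holonomy is not $\Spin(7)$. By semicontinuity it is $\SU(4)$. So $\Phi_\epsilon=\frac12\omega'^2+\re\Omega'$ for a Calabi-Yau structure $(\omega',\Omega')$. The covariant derivative of $\omega'$ for the cone metric is $O(r^{\lambda-1})$. Integration along rays gives $\omega'=\omega_\infty+O(r^\lambda)$, where $\omega_\infty$ is parallel on $C$. It lies in the rank 7 summand of $\Lambda^2$, so its $(1,1)$ part is a multiple of $\omega_C$. A parallel $(2,0)$-form is multiplied by $e^{2i\tau}$ under the Reeb flow at time $\tau$. On $K_B$ this flow has period $\pi/2$, so such a form vanishes. Hence $\omega_\infty=\pm\omega_C$.

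After replacing $(\omega',\Omega')$ by $(-\omega',\bar\Omega')$ if necessary, both $\omega'-\omega_C$ and $\Omega'-\Omega_C$ are $O(r^\lambda)$. Since $\Omega'$ is decomposable, its $(2,2)$ part on $C$ is $O(r^{2\lambda})$. Taking the $(2,2)$ part of $\Phi_\epsilon-\Phi_C$ therefore gives
\[(\omega'-\omega_C)^{1,1}=\epsilon r^{m-2}\beta+O(r^a).\]
The $(1,1)$ part of a closed 2-form is killed by $\partial\bar\partial$. Since $a<\lambda$, it follows that $\partial\bar\partial(r^{m-2}\beta)=0$. But the part of this form which contains $e\wedge\bar e$ is $\frac14(m-2)^2r^{m-2}e\wedge\bar e\wedge\beta$, and $m>2$. This is a contradiction.
\end{proof}

It remains to find $B$. Let $B_0=\{x_0x_1=x_2x_3=x_4x_5\}\subset\mathbb{CP}^5$. It is a toric threefold with six nodes and eight invariant divisors, so its smooth part has $b_2\ge5$. Its pencil of quadrics is diagonalizable and the discriminant has three double roots, so $B_0$ is GIT polystable.

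The following known results are used. By Theorem 1.1 of \cite{SpottiSun}, $B_0$ has a K\"ahler-Einstein metric $\omega_{B_0}$ which is the Gromov-Hausdorff limit of K\"ahler-Einstein metrics $\omega_j$ on smooth intersections of two quadrics $B_j$. The convergence is smooth away from the nodes \cite{DS}. At each node, both cones in the two-step degeneration of \cite{DS} are the three-dimensional Stenzel cone \cite{LiXu,LWX}. By Theorem 1.1 of \cite{Zhang}, $\omega_{B_0}$ is asymptotic to this cone with a positive rate.

The next proposition is the counterpart of the light massive fields expected near a conifold transition in physics \cite{GMS}.

\begin{proposition}
The smallest positive eigenvalue of the Hodge Laplacian on 2-forms of $B_j$ tends to 0.
\end{proposition}
\begin{proof}
On the smooth part of $B_0$, choose a closed 2-form $\alpha$ whose class is not a multiple of $[\omega_{B_0}]$. It can be taken to be pulled back from the link near each node, so that $|\alpha|\lesssim r^{-2}$. By Poincar\'e duality, there is a compactly supported closed 4-form $\tau$ with $\int\tau\wedge\alpha=1$ and $\int\tau\wedge\omega_{B_0}=0$.

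For large $T$, put $\alpha_T=\chi(3+T^{-1}\log r)\alpha$ near the nodes and $\alpha_T=\alpha$ elsewhere. This form has compact support and equals $\alpha$ on the support of $\tau$. Since the real dimension is 6,
\[\|d\alpha_T\|_{L^2}^2\lesssim\int_{e^{-2T}}^{e^{-T}}(Tr)^{-2}r^{-4}r^5\,dr=T^{-1}.\]

Fix $T$, and transfer $\alpha_T$ and $\tau$ to $B_j$ for large $j$. Since $b_2(B_j)=1$, the Hodge decomposition has the form $\alpha_T=c_j\omega_j+d\gamma_j+\beta_j$, with $\beta_j$ coexact and $c_j$ bounded. Since $\int\tau\wedge\omega_j\to0$, it follows that $\int\tau\wedge\beta_j\to1$. So $\liminf_j\|\beta_j\|_{L^2}\ge\|\tau\|_{L^2}^{-1}$, while $d\beta_j=d\alpha_T$. The upper limit of the Rayleigh quotients of the $\beta_j$ is therefore at most a fixed multiple of $T^{-1}$. Let $T\to\infty$.
\end{proof}

So $B_j$ has an eigenvalue in $(0,8)$ for all large $j$. This completes the proof of Theorem \ref{AC}.

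\begin{thebibliography}{99}
\bibitem{Anderson} M. Anderson, Ricci curvature bounds and Einstein metrics on compact manifolds, J. Amer. Math. Soc. 2 (1989).
\bibitem{BKN} S. Bando, A. Kasue, H. Nakajima, On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth, Invent. Math. 97 (1989).
\bibitem{Bazaikin} Y. Bazaikin, A compact nonformal manifold with holonomy Spin(7), arXiv:2611.29751.
\bibitem{BS} R. Bryant, S. Salamon, On the construction of some complete metrics with exceptional holonomy, Duke Math. J. 58 (1989).
\bibitem{Calabi} E. Calabi, M\'etriques k\"ahl\'eriennes et fibr\'es holomorphes, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem{CDDF} A. Ceresole, G. Dall'Agata, R. D'Auria, S. Ferrara, M-theory on the Stiefel manifold and 3d conformal field theories, JHEP 03 (2000).
\bibitem{Chan} Y.-M. Chan, Desingularizations of Calabi-Yau 3-folds with conical singularities II: the obstructed case, Q. J. Math. 60 (2009).
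\bibitem{CheegerTian} J. Cheeger, G. Tian, On the cone structure at infinity of Ricci flat manifolds with Euclidean volume growth and quadratic curvature decay, Invent. Math. 118 (1994).
\bibitem{Chen} G. Chen, G$_2$ manifolds with nodal singularities along circles, arXiv preprint, September 2018.
\bibitem{ChiuSz} S.-K. Chiu, G. Sz\'ekelyhidi, Higher regularity for singular K\"ahler metrics, Duke Math. J. 172 (2023).
\bibitem{Clancy} R. Clancy, New examples of compact manifolds with holonomy Spin(7), arXiv:1012.3571.
\bibitem{ConlonHein} R. Conlon, H.-J. Hein, Asymptotically conical Calabi-Yau manifolds, I, Duke Math. J. 162 (2013).
\bibitem{DS} S. Donaldson, S. Sun, Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry, Acta Math. 213 (2014); II, J. Differential Geom. 107 (2017).
\bibitem{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, Singular K\"ahler-Einstein metrics, J. Amer. Math. Soc. 22 (2009).
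\bibitem{FHN} L. Foscolo, M. Haskins, J. Nordstr\"om, Complete noncompact G$_2$-manifolds with ALC asymptotics, arXiv:2604.14704.
\bibitem{Gallot} S. Gallot, \'Equations diff\'erentielles caract\'eristiques de la sph\`ere, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem{GMS} B. Greene, D. Morrison, A. Strominger, Black hole condensation and the unification of string vacua, Nuclear Phys. B 451 (1995).
\bibitem{GST} S. Gukov, J. Sparks, D. Tong, Conifold transitions and five-brane condensation in M-theory on Spin(7) manifolds, arXiv:hep-th/0207244.
\bibitem{HeinSun} H.-J. Hein, S. Sun, Calabi-Yau manifolds with isolated conical singularities, Publ. Math. IH\'ES 126 (2017).
\bibitem{JoyceNew} D. Joyce, A new construction of compact 8-manifolds with holonomy Spin(7), J. Differential Geom. 53 (1999).
\bibitem{JoyceBook} D. Joyce, Compact manifolds with special holonomy, Oxford University Press, 2000.
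\bibitem{Karigiannis} S. Karigiannis, Desingularization of G$_2$ manifolds with isolated conical singularities, Geom. Topol. 13 (2009).
\bibitem{KL} S. Karigiannis, J. Lotay, Deformation theory of G$_2$ conifolds, Comm. Anal. Geom. 28 (2020).
\bibitem{Lehmann1} F. Lehmann, Geometric transitions with Spin(7) holonomy via a dynamical system, Comm. Math. Phys. 394 (2022).
\bibitem{Lehmann2} F. Lehmann, Deformations of asymptotically conical Spin(7)-manifolds, Comm. Anal. Geom. 32 (2024), arXiv:2101.10310.
\bibitem{LWX} C. Li, X. Wang, C. Xu, Algebraicity of the metric tangent cones and equivariant K-stability, J. Amer. Math. Soc. 34 (2021).
\bibitem{LiXu} C. Li, C. Xu, Stability of valuations: higher rational rank, Peking Math. J. 1 (2018).
\bibitem{LM} R. Lockhart, R. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem{Majewski} V. Majewski, Spin(7)-orbifold resolutions, arXiv:2509.16057.
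\bibitem{MP} V. Maz'ya, B. Plamenevskii, Estimates in $L_p$ and in H\"older classes and the Miranda-Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary, Math. Nachr. 81 (1978).
\bibitem{MS} A. Moroianu, U. Semmelmann, The Hermitian Laplace operator on nearly K\"ahler manifolds, Comm. Math. Phys. 294 (2010).
\bibitem{SpottiSun} C. Spotti, S. Sun, Explicit Gromov-Hausdorff compactifications of moduli spaces of K\"ahler-Einstein Fano manifolds, arXiv:1705.00377.
\bibitem{Stenzel} M. Stenzel, Ricci-flat metrics on the complexification of a compact rank one symmetric space, Manuscripta Math. 80 (1993).
\bibitem{Zhang} J. Zhang, On polynomial convergence to tangent cones for singular K\"ahler-Einstein metrics, arXiv:2407.07382.
\end{thebibliography}

\end{document}
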